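\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\tube}[1]{{]#1[}}

\numberwithin{equation}{section}
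\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title[A motivic volume for retract rationality]{A motivic volume for retract rationality in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cO$ be any discrete valuation ring, of equal or mixed characteristic. Take the alternating sum of the strata of a toroidal degeneration over $\cO$ in the free abelian group on the isomorphism classes of the birational category of Kahn and Sujatha. We show that it depends only on the class of the generic fiber. Thus the obstruction to stable rationality of Nicaise, Shinder and Ottem has a counterpart in every characteristic, and this counterpart obstructs retract rationality and $\Aa^1$-connectedness. The sum is realized as the Euler characteristic of a Berkovich space with coefficients in a sheaf of $R$-equivalence classes. Weak factorization is not used, and only toric singularities are resolved.
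\end{abstract}

\maketitle

\section{Introduction}

Let $\cO$ be a discrete valuation ring with fraction field $K$ and residue field $k$. When $k$ has characteristic zero, the motivic integration of Hrushovski and Kazhdan \cite{HK} attaches to a semi-algebraic set over $K$ a virtual $k$-variety, its motivic volume. Forey relates this volume to Ayoub's rigid analytic motives in \cite{For}. For the tube of a proper subset of the special fiber of a model of a smooth variety, he shows that its realization is the class of the cohomological motive of the tube. After realization, the volume is therefore the Euler characteristic of an intrinsic object.

The Lefschetz class is invertible in Forey's target. At the opposite extreme, Nicaise and Shinder \cite{NS} set it equal to zero. What remains is the stable birational volume. If $\cX$ is a strictly semi-stable model whose special fiber has components $E_i$, and $E_I=\bigcap_{i\in I}E_i$, it is the element
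\begin{equation}\label{eq-sb}
\Vol_{\mathrm{sb}}(\cX_K)=\sum_{I\neq\emptyset}(-1)^{|I|-1}[E_I]
\end{equation}
of the free abelian group $\Zz[\SB(k)]$ on stable birational types. Kontsevich and Tschinkel \cite{KT} refine it to birational types. Since the target is free, proving stable irrationality comes down to showing that some stratum does not cancel. Nicaise and Ottem \cite{NO}, and then Moe \cite{Moe}, apply this to tropical degenerations with many strata.

The method has two limitations. It relies on characteristic zero, and it says nothing about retract rationality. Pavic and Schreieder \cite{PS} introduced a cycle-theoretic substitute that has neither limitation, and several results of \cite{NO,Moe} have been strengthened with it, see \cite{LSk,LS}. When it applies, it even rules out decompositions of the diagonal. But it requires control of Chow groups in each example and, to our knowledge, its applications go through degenerations without triple intersections. The aim of this paper is to remove both limitations from formula \eqref{eq-sb} itself.

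For a field $F$, let $\cB(F)$ be the birational category of Kahn and Sujatha \cite{KaSu}. Its objects are the connected smooth projective $F$-varieties, and
\[
\Hom(X,Y)=Y(F(X))/R,
\]
where $R$ is Manin's $R$-equivalence. We call its isomorphism classes \emph{$R$-types}, and denote their set by $\RT(F)$. Stably birational varieties have the same $R$-type. Retract rational varieties have the $R$-type of a point. By Asok and Morel \cite{AM}, the varieties with the $R$-type of a point are exactly the $\Aa^1$-connected ones.

Toroidal models and their inner strata are defined in Section \ref{sec-models}. A projective strictly semi-stable model is toroidal, and its inner strata are the connected components of the $E_I$. For a toroidal model $\cX$ we set
\[
\Vol(\cX)=\sum_{S\ \mathrm{inner}}(-1)^{\codim S}[S]\in\Zz[\RT(k)],
\]
where $[S]$ is the $R$-type of a resolution of $S$ and the codimension is taken in $\cX_k$. Our main result is the following.

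\begin{Theorem}\label{thm-main}
Let $\cO$ be any discrete valuation ring. Let $X$ and $X'$ be connected smooth projective $K$-varieties with toroidal models $\cX$ and $\cX'$. If $X$ and $X'$ have the same $R$-type, then
\[
\Vol(\cX)=\Vol(\cX')\quad\text{in }\Zz[\RT(k)].
\]
In particular, if $X$ is retract rational, or only $\Aa^1$-connected, then $\Vol(\cX)=[\Spec k]$.
\end{Theorem}

For example, if exactly one inner stratum fails to be $\Aa^1$-connected, then $X$ is not retract rational. There is no condition on the dual complex or on the residue field. As far as we know, the theorem is new even in characteristic zero, where it shows that $\Vol_{\mathrm{sb}}$ descends to a ring morphism on $R$-types (Corollary \ref{cor-char0}). For smooth models it is essentially the specialization of $R$-equivalence \cite{Kol,Mad}.

As in \cite{For}, the equality comes from an identification of the volume with an Euler characteristic. Let $\Zz\cB(k)$ be the additive category freely generated by $\cB(k)$. For a strictly semi-stable model, the inclusions of strata define in $\Zz\cB(k)$ a complex
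\[
C(\cX):\quad\cdots\to\bigoplus_{|I|=3}E_I\to\bigoplus_{|I|=2}E_I\to\bigoplus_{|I|=1}E_I .
\]

\begin{Theorem}\label{thm-complex}
Let $\cX$ be a projective strictly semi-stable $\cO$-scheme with connected generic fiber $X$. Up to homotopy equivalence, $C(\cX)$ depends only on the $R$-type of $X$. If $X$ is $\Aa^1$-connected, then for every field $L\supseteq k$ the sequence
\[
\cdots\to\bigoplus_{|I|=2}\Zz[E_I(L)/R]\to\bigoplus_{|I|=1}\Zz[E_I(L)/R]\to\Zz\to0
\]
is exact.
\end{Theorem}

The proof has three steps. For each object $V$ of $\cB(k)$, we construct a sheaf on the Berkovich space $X^\an$ whose stalk at $x$ is $\Zz[V(\kappa(x))/R]$, where $\kappa(x)$ is the residue field of $\mathcal H(x)$. Its cohomology depends only on the $R$-type of $X$. Next we compute this cohomology on the tubes of the strata, following the pattern of \cite{AIS,For} and using Berkovich's retraction \cite{Ber}. Finally a trace argument shows that the resulting complex, as a functor of $V$, determines an element of the \emph{free} group $\Zz[\RT(k)]$. For $V=\Spec k$ the sheaf is constant, and the idea of replacing weak factorization by a Berkovich space is then the one used by Thuillier \cite{Thu} for dual complexes.

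As applications we obtain, for $R$-types and in every characteristic, the tropical formula of \cite{NO} (Theorem \ref{thm-trop}), and the theorems on variation and on increasing the degree of hypersurfaces from \cite{Shi,NO} (Theorem \ref{thm-hyp}).

We stress what is not proved here. We do not show that \eqref{eq-sb} is well defined in $\Zz[\SB(k)]$ when $k$ has positive characteristic, nor that stable rationality specializes in mixed characteristic. We prove invariance only after passing to $R$-types, and the existence of a toroidal model is a hypothesis. A Lean project announcing resolution and weak factorization over perfect fields of positive characteristic is reported in \cite{Zha}. We have not examined it and do not use it.

Section \ref{sec-R} collects what is needed on $R$-equivalence and contains the trace argument. The sheaf is built in Section \ref{sec-real}. Theorems \ref{thm-main} and \ref{thm-complex} are proved in Section \ref{sec-tubes}, and Section \ref{sec-app} gives the applications.

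\section{Preliminaries on $R$-equivalence}\label{sec-R}

In this section $k$ is an arbitrary field. The results of Sections \ref{sec-places} and \ref{sec-cat} are essentially known, see \cite{AM,KaSu,Kol,Mad}. We include proofs because we need them for places of arbitrary rank. Section \ref{sec-euler} defines the Euler characteristic.

\subsection{Places}\label{sec-places}

A $k$-place from $L$ to $L'$ is a valuation ring of $L$ containing $k$, together with a $k$-embedding of its residue field in $L'$. Field extensions are places. If $V\subseteq\Pp^N_k$ is a projective variety, a place induces a reduction map $V(L)\to V(L')$. We write $h_V(L)=V(L)/R$ for the quotient by the equivalence relation generated by $f(0)\sim f(\infty)$, for all $f:\Pp^1_L\to V_L$.

\begin{Lemma}\label{lem-newton}
Let $O\supseteq k$ be a valuation ring with residue field $\kappa$. Let $a=\sum a_js^j\in O[[s]]^{N+1}$ satisfy the homogeneous equations of $V$, and assume that its reduction $\bar a$ is nonzero. Let $i_0$ and $i_1$ be the orders in $s$ of $a$ and $\bar a$. Then the reductions of the points $[a_{i_0}]$ and $[a_{i_1}]$ of $\Pp^N$ are $R$-equivalent points of $V(\kappa)$.
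\end{Lemma}

\begin{proof}
We may assume $i_0<i_1$. Let $v$ be the valuation, $\Gamma$ its value group, and $v_j$ the least valuation of a coordinate of $a_j$. Form in $\Qq\times\Gamma_\Qq$ the Newton polygon of the points $(j,v_j)$ with $i_0\le j\le i_1$. It suffices to join the reductions of $[a_l]$ and $[a_{l'}]$ in $V$ whenever $l<l'$ are the ends of an edge.

The edge has slope $-\gamma$ with $\gamma>0$. Let $J$ be the set of all $j\ge0$ at which $v_j+j\gamma$ is minimal. Since $v_j+j\gamma>i_1\gamma$ for $j>i_1$, we have $\min J=l$ and $\max J=l'$. Let $e$ be the order of $\gamma$ modulo $\Gamma$. It divides $j-l$ for $j\in J$. Choose $\lambda,c$ with $v(\lambda)=v_l$ and $v(c)=e\gamma$, and set
\[
b(\sigma)=\sum_{j\in J}\overline{\lambda^{-1}c^{(j-l)/e}a_j}\;\sigma^{(j-l)/e}\in\kappa[\sigma]^{N+1}.
\]
Let $Q$ be a homogeneous equation of $V$, of degree $d$. The coefficient of $\sigma^m$ in $Q(b)$ is the reduction of $\lambda^{-d}c^m$ times the coefficient of $s^{dl+em}$ in $Q(a)$, because the terms involving an index outside $J$ have positive valuation. Hence $Q(b)=0$, and $b$ defines the required morphism $\Pp^1_\kappa\to V_\kappa$.
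\end{proof}

\begin{Proposition}\label{prop-places}
Reduction along a place respects $R$-equivalence. For an indeterminate $u$, the map $h_V(L)\to h_V(L(u))$ is bijective.
\end{Proposition}

\begin{proof}
Write a morphism $\Pp^1_L\to V_L$ as $a=\sum_{j=0}^da_js^j$ with $a_0,a_d\ne0$, scaled so that $a$ is integral and $\bar a\neq0$. Apply Lemma \ref{lem-newton} to $a(s)$ and to $s^da(1/s)$. It joins the reductions of $[a_0]$ and $[a_d]$ to two points of the rational curve $\bar a$. This proves the first assertion.

For the second, the place $u=0$ gives a retraction. A point of $V(L(u))$ is a morphism $f:\Pp^1_L\to V_L$, and $f_{L(u)}$ joins this point to $f(0)$.
\end{proof}

Thus $h_V$ is a functor on the category of fields over $k$ and $k$-places.

\subsection{The birational category}\label{sec-cat}

We define a morphism $E\to V$ in $\cB(k)$ to be a natural transformation $h_E\to h_V$. The next proposition shows that this agrees with the description in the introduction.

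\begin{Proposition}\label{prop-yoneda}
Let $E$ and $V$ be connected smooth projective $k$-varieties.
\begin{enumerate}
\item Evaluation at the generic point is a bijection $\Hom(E,V)\to h_V(k(E))$.
\item For every $\theta\in\Hom(E,V)$, there is a finite partition of $E$ into locally closed subvarieties on each of which $\theta$ is induced by a morphism to $V$.
\end{enumerate}
\end{Proposition}

\begin{proof}
A regular point $z$ of an integral variety $Z$ is the center of a place from $k(Z)$ to $k(z)$. This gives injectivity in (1). It also shows that, for $Z\subseteq E$ closed and integral, a representative of the image under $\theta$ of the generic point of $Z$ induces $\theta$ on a dense open subset of $Z$. So (2) follows by noetherian induction.

For surjectivity, let $\psi\in V(k(E))$. We may assume $n=\dim E\geq1$. Given $e\in E(L)$, choose an open subset of $E$ containing $e$ on which there are \'etale coordinates $t=(t_1,\dots,t_n)$ and on which $\psi=[\psi_0:\dots:\psi_N]$ with the $\psi_j$ regular. Expand the $\psi_j$ at $e$ and substitute $t=t(e)+su$, with indeterminates $u=(u_1,\dots,u_n)$. We get a nonzero series $a\in L[u][[s]]^{N+1}$ satisfying the equations of $V$. Let
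\[
\theta_\psi(e)\in h_V(L(u))=h_V(L)
\]
be the class of its lowest coefficient. This is the value of $\psi$ at the generic point of the exceptional divisor of the blow-up of $E_L$ at $e$, so it is independent of the choices. If $\psi$ is defined at $e$, it is the class of $\psi(e)$.

The construction commutes with field extensions. Let $O\supseteq k$ be a valuation ring of $L$, and choose the open subset to contain the reduction $\bar e$ of $e$. Then $a$ has coefficients in $O[u]$, and $\bar a$ is the series attached to $\bar e$. Lemma \ref{lem-newton}, applied to the Gauss valuation on $L(u)$, shows that $\theta_\psi(e)$ reduces to $\theta_\psi(\bar e)$. So $\theta_\psi$ commutes with places.

Finally let $f:\Pp^1_L\to E_L$, viewed as a point over $L(z)$. Both $\theta_\psi(f(0))$ and $\theta_\psi(f(\infty))$ are reductions of $\theta_\psi(f)\in h_V(L(z))=h_V(L)$, so they are equal. Thus $\theta_\psi$ is a natural transformation $h_E\to h_V$, and it sends the generic point to $\psi$.
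\end{proof}

It follows that composition in $\cB(k)$ extends the composition of rational maps whenever the latter is defined. Moreover $h_{E\times V}=h_E\times h_V$, and $h_{\Pp^n}$ is a point. This justifies what was said in the introduction about stably birational and retract rational varieties.

\begin{Proposition}\label{prop-univ}
Let $G$ be a contravariant functor on connected smooth $k$-varieties that inverts dense open immersions and the projections $X\times\Aa^1\to X$. Then $X\mapsto G(X)$ defines a contravariant functor on $\cB(k)$.
\end{Proposition}

\begin{proof}
A rational map $\varphi:X\dashrightarrow Y$ defines $G(\varphi):G(Y)\to G(X)$. Since $G$ inverts the projections $U\times\Pp^1\to U$, the sections $0$ and $\infty$ have the same effect. So $G(\varphi)$ depends only on the class of $\varphi$ in $h_Y(k(X))$.

Let $X,Y,Z$ be projective, let $\psi:Y\dashrightarrow Z$, and let $\omega:X\dashrightarrow Z$ represent $\theta_\psi(\varphi)$. We must show that $G(\omega)=G(\varphi)G(\psi)$, and may assume $\dim Y\ge1$. Take a dense open $U\subseteq X$ on which $\varphi$ is defined and $\varphi^*T_Y$ is trivial. Blow up the graph of $\varphi$ in the component of $U\times Y$ that contains it. Let $B$ be the open subset of the blow-up where the rational map $r$ to $Z$ is defined, $q:B\to Y$ the projection, and $D\subset B$ the exceptional divisor.

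We have $G(r)=G(q)G(\psi)$, because this holds on a dense open subset of $B$. By the construction of $\theta_\psi$, the map $r|_D$ is $R$-equivalent over $k(D)$ to $\omega\circ\pi$, where $\pi:D\to U$ is the projection. Restricting to $D$ gives $G(\pi)G(\omega)=G(\pi)G(\varphi)G(\psi)$. As $D$ is dense and open in a product of $U$ with a projective space, $G(\pi)$ is invertible.
\end{proof}

\subsection{Landing in $\Zz[\RT(k)]$}\label{sec-euler}

Let $\cA$ be the abelian category of functors from $\cB(k)$ to abelian groups. For a field $L\supseteq k$, define $\sP_L\in\cA$ by
\[
\sP_L(V)=\Zz[h_V(L)].
\]
A finitely generated purely transcendental extension of $L$ does not change $\sP_L$. For $E\in\cB(k)$ write $\sP_E=\sP_{k(E)}$. By Proposition \ref{prop-yoneda} and Yoneda's lemma, $\sP_E$ is projective, and $E\mapsto\sP_E$ is a fully faithful contravariant functor from $\Zz\cB(k)$ to $\cA$.

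Call an object of the derived category $D(\cA)$ \emph{finite} if it is isomorphic to a bounded complex $C$ whose terms are finite sums $C^q=\bigoplus_i\sP_{E_{q,i}}$.

\begin{Proposition}\label{prop-trace}
The element $\chi(C)=\sum_{q,i}(-1)^q[E_{q,i}]\in\Zz[\RT(k)]$ depends only on the isomorphism class of $C$ in $D(\cA)$.
\end{Proposition}

\begin{proof}
An isomorphism between bounded complexes of projectives is represented by a homotopy equivalence. Its cone is contractible, so the even and odd parts of the cone are isomorphic. It therefore suffices to show that if $\bigoplus A_i\simeq\bigoplus B_j$ in $\Zz\cB(k)$, then each object $S$ is isomorphic to as many $A_i$ as $B_j$.

We use a coordinate of the Hattori--Stallings trace. Say that an endomorphism $f:X\to X$ in $\cB(k)$ has \emph{type $S$} if there are $u:S\to X$, $v:X\to S$ and $n\ge1$ with
\[
vu=\mathrm{id}_S,\qquad fu=u,\qquad uv=f^n.
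\]
This is a form of shift equivalence with $\mathrm{id}_S$. The identity of $X$ has type $S$ if and only if $X\simeq S$. If $f=gh$ has type $S$, then so does $hg$, as shown by $hu$, $vg$ and $n+1$.

For an endomorphism of an object of $\Zz\cB(k)$, let $\mathrm{tr}_S$ be the sum, over its diagonal entries, of the coefficients of the morphisms of type $S$. By the last remark, $\mathrm{tr}_S(\alpha\beta)=\mathrm{tr}_S(\beta\alpha)$. Taking $\alpha$ and $\beta$ to be inverse isomorphisms gives the result.
\end{proof}

\section{Realization for analytic spaces}\label{sec-real}

We return to the notation $\cO$, $K$, $k$, and fix a uniformizer $\varpi$. Analytic spaces are good Hausdorff Berkovich spaces over the completion $\widehat K$, and $X^\an$ means $(X_{\widehat K})^\an$. We construct the sheaf in Section \ref{sec-sheaf}, study homotopies in Section \ref{sec-homot}, and obtain a functor on $\cB(K)$ in Section \ref{sec-psi}.

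\subsection{The sheaf of $R$-equivalence classes}\label{sec-sheaf}

Let $W$ be an analytic space and $V\subseteq\Pp^N_k$ an object of $\cB(k)$. A tuple $f=(f_0,\dots,f_N)$ of analytic functions without common zero on an open subset of $W$ has at each point $x$ a reduction $\tilde f(x)\in\Pp^N(\kappa(x))$. We call $f$ a \emph{presentation} for $V$ if $\tilde f(x)\in V(\kappa(x))$ for all $x$.

\begin{Lemma}\label{lem-sheaf}
Let $x\in W$.
\begin{enumerate}
\item Every point of $V(\kappa(x))$ is $\tilde f(x)$ for some presentation $f$ near $x$.
\item Let $\theta\in\Hom(V,V')$, and let $f,f'$ be presentations for $V,V'$ near $x$. If the equality $\theta(\tilde f(y))=\tilde f'(y)$ in $h_{V'}(\kappa(y))$ holds for $y=x$, it holds for all $y$ near $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The image of $\cO_{W,x}$ is dense in $\mathcal H(x)$, so the coordinates of the point lift to germs $f_i$. The condition $\tilde f(y)\in V$ reads $|Q(f(y))|<\max_i|f_i(y)|^{\deg Q}$, where $Q$ runs over homogeneous lifts of the equations of $V$. It is open.

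(2) Otherwise there is an ultrafilter converging to $x$ for which the equality fails at almost every $y$. Let $\kappa^*$ be the ultraproduct of the fields $\kappa(y)$. Let $A\subseteq\cO_{W,x}$ be the ring of germs $g$ with $|g(y)|\le1$ for almost every $y$. Reduction gives ring morphisms $A\to\kappa(x)$ and $A\to\kappa^*$. If $|g(x)|<1$, then $|g|<1$ near $x$. So the second morphism factors through the image $O$ of the first.

If $|g(x)|=1$, then $g$ or $1/g$ lies in $A$. Hence $O$ is a valuation ring of $\kappa(x)$. If $g\in A$ has nonzero image in $\kappa^*$, then $|g(y)|=1$ almost everywhere, so $1/g\in A$. Thus the kernel of $O\to\kappa^*$ is the maximal ideal, and we have a $k$-place from $\kappa(x)$ to $\kappa^*$.

Dividing $f$ by a coordinate whose absolute value is almost everywhere maximal, we see that this place sends $\tilde f(x)$ to $z=(\tilde f(y))_y\in V(\kappa^*)$. Likewise it sends $\tilde f'(x)$ to $z'=(\tilde f'(y))_y$. Since $\theta$ commutes with places, $\theta(z)$ is the class of $z'$.

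The point $z$ lies in one piece of the partition of Proposition \ref{prop-yoneda}(2), on which $\theta$ is given by a morphism $\psi$. Almost every $\tilde f(y)$ lies in the same piece. A chain of rational curves over $\kappa^*$ from $\psi(z)$ to $z'$ involves finitely many coefficients. By \L o\'s's theorem it yields a chain from $\psi(\tilde f(y))$ to $\tilde f'(y)$ for almost every $y$, a contradiction.
\end{proof}

By the lemma with $\theta=\mathrm{id}$, the graphs of the presentations make $\coprod_{x}h_V(\kappa(x))$ into an \'etal\'e space over $W$, independent of the projective embedding of $V$. Let $\cF_V$ be the free abelian sheaf on this sheaf of sets. By the lemma for general $\theta$, it is functorial in $V\in\cB(k)$. We obtain a sheaf $\cF$ with values in $\cA$ and with stalks
\[
\cF_x=\sP_{\kappa(x)} .
\]
Presentations pull back, so a morphism $g:W'\to W$ induces $g^{-1}\cF\to\cF$. On a topological subspace of $W$ we use the restriction of $\cF$.

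Godement resolutions give $R\Gamma(W,\cF)\in D(\cA)$, contravariant in $W$. Its value at $V$ is $R\Gamma(W,\cF_V)$. So isomorphisms can be checked for one $V$ at a time, on ordinary sheaf cohomology.

\subsection{Homotopies}\label{sec-homot}

\begin{Lemma}\label{lem-homot}
Let $\cG$ be an abelian sheaf on a locally compact Hausdorff space $W$, and $p:W\times[0,1]\to W$ the projection. Let $H:W\times[0,1]\to W$ be continuous with $H_0=\mathrm{id}$. Suppose that over $W\times[0,1)$ there is a morphism $h:H^{-1}\cG\to p^{-1}\cG$ which is the identity over $W\times\{0\}$. If $W'\subseteq W$ is locally closed, stable under $H$, and contains the image of $H_1$, then the restriction $H^*(W,\cG)\to H^*(W',\cG)$ is bijective.
\end{Lemma}

\begin{proof}
For $\Omega\subseteq W$ open and $J$ an interval, the sections of $p^{-1}\cG$ on $\Omega\times J$ are those of $\cG$ on $\Omega$. So $p^{-1}\cG$ is the direct image of its restriction to $W\times[0,1)$, and $h$ extends to $W\times[0,1]$.

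By proper base change, $H^*(W\times[0,1],p^{-1}\cG)=H^*(W,\cG)$. Hence $(H_1,h_1)$ induces the same map on cohomology as $(H_0,h_0)$, namely the identity. As $H_1$ lands in $W'$, the pair $(H_1,h_1)$ provides a left inverse to the restriction. The same argument on $W'$ shows that it is a right inverse.
\end{proof}

Most of our pairs $(H,h)$ arise as follows. Let $W$ be an analytic space and $\Bb$ a polydisc. Let $\sigma(y,\rho)\in W\times\Bb$ be the Gauss point of radius $\rho$ in the fiber over $y$, with a fixed $K$-rational center. The map $\sigma$ is continuous, and $\kappa(\sigma(y,\rho))$ is purely transcendental over $\kappa(y)$. By Proposition \ref{prop-places}, the map $p^{-1}\cF\to\sigma^{-1}\cF$ is an isomorphism. Any morphism $\mu:W\times\Bb\to W$ therefore gives
\begin{equation}\label{eq-gauss}
H=\mu\circ\sigma,\qquad h:H^{-1}\cF\to\sigma^{-1}\cF\simeq p^{-1}\cF .
\end{equation}

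\subsection{Definition of $\Psi$}\label{sec-psi}

For a smooth $K$-variety $X$, set $\Psi(X)=R\Gamma(X^\an,\cF)$.

\begin{Proposition}\label{prop-psi}
The functor $\Psi$ inverts the projections $X\times\Aa^1\to X$ and dense open immersions. Hence it defines a contravariant functor $\cB(K)\to D(\cA)$.
\end{Proposition}

\begin{proof}
Let the closed unit disc act on $(X\times\Aa^1)^\an$ by multiplication on $\Aa^1$. Apply \eqref{eq-gauss} along the path of Gauss points that goes from $1$ to the maximal point of the disc and then to $0$. By Lemma \ref{lem-homot}, restriction to the zero section is an isomorphism.

Let $j:U\to X$ be a dense open immersion. We show that $\cF\to Rj^\an_*\cF$ is an isomorphism. This is local, so assume that $X=\Spec A$ has an \'etale map $t:X\to\Aa^n$. The affinoid domains
\[
W=\{|a_i|\le c_i,\ |b_l|\ge d_l\},
\]
with $c_i,d_l>0$, finitely many $a_i,b_l\in A$, and the $a_i$ generating $A$, form a basis of neighborhoods of each point. It suffices to show that $H^*(W,\cF)\to H^*(W\cap U^\an,\cF)$ is bijective.

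By the implicit function theorem, for a closed polydisc $\Bb$ of small radius $r$ with coordinates $u$, there is a morphism $\mu:W\times\Bb\to X^\an$ with $\mu(y,0)=y$ and $t\circ\mu=t+u$. For $r$ smaller still, it takes values in $W$. At $\sigma(y,\rho)$ with $0<\rho\leq r$, the coordinates of $t+u$ are algebraically independent over $\widehat K$. So $H(y,\rho)$ lies over a generic point of $X_{\widehat K}$, hence in $U^\an$. Lemma \ref{lem-homot} applies with $W'=W\cap U^\an$.

The last assertion follows from Proposition \ref{prop-univ}, applied over $K$.
\end{proof}

\section{Cohomology of tubes}\label{sec-tubes}

After defining toroidal models in Section \ref{sec-models}, we compute the cohomology of the tube of a stratum in Section \ref{sec-onetube}. The two theorems of the introduction are deduced in Section \ref{sec-proofs}.

\subsection{Toroidal models}\label{sec-models}

Let $M$ and $N$ be dual lattices, $\Tt=\Spec K[M]$, and $v$ the normalized valuation of $K$. Let $\Delta\subseteq N_\Rr$ be a rational polyhedron that contains no line and whose vertices lie in $N$. Let $\cY_\Delta$ be the spectrum of the $\cO$-algebra spanned by the monomials $cz^m$ with $v(c)+\langle m,\cdot\rangle\ge0$ on $\Delta$.

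We use the following standard facts, see \cite{KKMS,Gub}. The torus orbits in the special fiber correspond to the nonempty faces $\delta$ of $\Delta$. The orbit closure $Y_\delta$ is normal, has codimension $\dim\delta$ in the special fiber, and is the union of the orbits of the faces containing $\delta$. Its function field is $k(M_\delta)$, where $M_\delta$ is the group of $m\in M$ that are constant on $\delta$. A point $x\in\Tt^\an$ reduces to the orbit of $\delta$ if and only if $\trop(x)$ lies in the relative interior $\delta^\circ$.

\begin{Definition}
Let $X$ be a connected smooth projective $K$-variety. A \emph{toroidal model} of $X$ is an integral flat projective $\cO$-scheme $\cX$ with a dense open subset $U\subseteq\cX_K$ birational to $X$, subject to the following condition. Every point of $\cX_k$ has an affine neighborhood $\cU$ with an \'etale $\cO$-morphism $\cU\to\cY_\Delta$, for some $\Delta$, such that $U\cap\cU$ is the preimage of $\Tt$.

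Let $E_i$ be the irreducible components of $\cX_k$. A \emph{stratum} is a connected component of some $E_I$, with its reduced structure. It is \emph{inner} if it is not contained in the closure of $\cX_K\setminus U$.
\end{Definition}

The strictly semi-stable models are those with $U=\cX_K$ for which each $\Delta$ can be taken to be a unimodular simplex. Smooth models are included.

Call a chart $\cU$ \emph{small} if the preimage $S_\delta\subseteq\cU$ of each $Y_\delta$ is irreducible or empty. Since the $S_\delta$ are normal, small charts cover $\cX_k$. An affine open subset of a small chart is small. If a stratum $S$ of $E_I$ meets a small chart $\cU$, then $S\cap\cU=S_\delta$, where $\delta$ is the smallest face containing the vertices that correspond to $I$. The stratum is inner exactly when $\delta$ is bounded.

In particular $S$ is integral. With the boundary cut out by the components of $\cX\setminus U$ not containing it, $S$ is Zariski locally \'etale over a toric variety. So it has a projective toroidal resolution, smooth over $k$ \cite{KKMS,Kato}. Hence $[S]\in\RT(k)$ is defined, and $\sP_{k(S)}$ is of the form $\sP_E$.

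For $Z\subseteq\cX_k$, the \emph{tube} $\tube{Z}$ is the set of points of $U^\an$ that reduce to $Z$. It is open if $Z$ is closed, and closed if $Z$ is open.

\subsection{The tube of a stratum}\label{sec-onetube}

\begin{Theorem}\label{thm-tube}
For every stratum $S$ of a toroidal model, $R\Gamma(\tube{S},\cF)\simeq\sP_{k(S)}$, placed in degree zero.
\end{Theorem}

We first work in a small chart $\cU=\Spec A$. For $\tau\in N_\Rr$, let $\eta_\tau\in\Tt^\an$ be the monomial point with tropicalization $\tau$. Let $\Sigma\subseteq\tube{\cU_k}$ be the set of points lying over some $\eta_\tau$. Let $\Delta'$ be the union of the faces $\delta$ with $S_\delta\neq\emptyset$.

\begin{Lemma}\label{lem-skel}
The map $\trop:\Sigma\to\Delta'$ is a homeomorphism. For each face $\delta\subseteq\Delta'$, the points over $\delta^\circ$ reduce to the generic point of $S_\delta$, and there $\cF$ is the constant sheaf $\sP_{k(S_\delta)}$.
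\end{Lemma}

\begin{proof}
Let $\tau\in\delta^\circ$. The point $\eta_\tau$ reduces to the generic point of $Y_\delta$. We have $\kappa(\eta_\tau)=k(M_\tau)$, where $M_\tau=\{m\mid\langle m,\tau\rangle\in\Zz\}$. This group contains $M_\delta$, because $\delta$ has a vertex in $N$. Since $M_\delta$ is saturated, $\kappa(\eta_\tau)$ is purely transcendental over $k(Y_\delta)$.

Pull $\cU$ back to the valuation ring of $\mathcal H(\eta_\tau)$. We get an \'etale scheme over a henselian ring. The points of $\tube{\cU_k}$ over $\eta_\tau$ correspond to the connected components of its finite part, hence to the points of its closed fiber, and they have the same residue fields. This closed fiber is empty if $S_\delta$ is empty. Otherwise it is the spectrum of $k(S_\delta)\otimes_{k(Y_\delta)}\kappa(\eta_\tau)$, which is a purely transcendental field extension of $k(S_\delta)$.

So $\Sigma\to\Delta'$ is a continuous bijection. It is proper, because $\tube{\cU_k}$ is the preimage of $\Tt^\an$ in the compact affinoid $W=\{x\in\cU_K^\an\mid|a(x)|\le1\text{ for all }a\in A\}$. Hence it is a homeomorphism.

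A point of $V(k(S_\delta))$ can be written $[\bar a_0:\dots:\bar a_N]$ with $a_i\in A$. Near each point of $\Sigma$ over $\delta^\circ$, the tuple $(a_i)$ is a presentation whose value over $\delta^\circ$ is the given point. This defines over $\delta^\circ$ a morphism from the constant sheaf $\sP_{k(S_\delta)}$ to $\cF$. It is bijective on stalks by Proposition \ref{prop-places}.
\end{proof}

\begin{Lemma}\label{lem-flow}
There is a pair $(H,h)$ on $\tube{\cU_k}$ as in Lemma \ref{lem-homot} with the following properties. The homotopy $H$ preserves $\trop$ and $\Sigma$, the map $H_\rho$ preserves reduction for $\rho<1$, and $H_1$ lands in $\Sigma$.
\end{Lemma}

\begin{proof}
This is Berkovich's retraction \cite{Ber}; we recall it in order to obtain $h$. Choose a basis of $M$. Since the chart is \'etale, the substitution $z^m\mapsto z^m(1+u)^m$ lifts uniquely to a morphism
\[
A\to A[[u_1,\dots,u_n]],\qquad a\mapsto\sum_\alpha D_\alpha(a)u^\alpha,\qquad D_0=\mathrm{id}.
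\]
It defines $\mu:W\times\Bb\to W$, where $\Bb$ is the open unit polydisc and $W$ is the affinoid above. So \eqref{eq-gauss} gives $(H,h)$ for $0\leq\rho<1$, with
\begin{equation}\label{eq-flow}
|a(H(x,\rho))|=\max_\alpha|D_\alpha(a)(x)|\,\rho^{|\alpha|}.
\end{equation}
The ring $A$ is noetherian, so the ideal generated by all the $D_\alpha(a)$ is generated by those with $|\alpha|\le n_a$, for some $n_a$. The maximum in \eqref{eq-flow} may therefore be taken over $|\alpha|\le n_a$, for all $x$ and $\rho$. It follows that $H$ extends continuously to $\rho=1$.

For $\rho<1$, formula \eqref{eq-flow} shows that $|a(H(x,\rho))|<1$ if and only if $|a(x)|<1$. The values $|z^m|$ are preserved for all $\rho$, so $H$ preserves $\tube{\cU_k}$ and $\trop$.

Let $g=\sum c_mz^m$. Its absolute value at $H(x,1)$ is the Gauss norm of $\sum c_mz^m(x)(1+u)^m$ in the variables $1+u_i$, that is, $\max_m|c_mz^m(x)|$. So $H(x,1)\in\Sigma$. Finally $D_\alpha(g)=\sum\binom m\alpha c_mz^m$. If $x\in\Sigma$, the maximum in \eqref{eq-flow} for $g$ is thus attained at $\alpha=0$, and $H(x,\rho)\in\Sigma$.
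\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tube}]
Let $\xi$ be the generic point of $S$, and let $\cU$ be a small chart with $S\cap\cU=S_\delta\ne\emptyset$. Identify $\Sigma$ with $\Delta'$. Then $\tube{\xi}\cap\Sigma=\delta^\circ$, and $\tube{S\cap\cU}\cap\Sigma$ is the open star $\mathrm{St}$, the union of the $\delta'^\circ$ with $\delta\subseteq\delta'\subseteq\Delta'$. Both tubes are stable under the homotopy of Lemma \ref{lem-flow}. By Lemma \ref{lem-homot}, restriction gives isomorphisms
\[
H^*(\tube{S\cap\cU},\cF)\simeq H^*(\mathrm{St},\cF),\qquad H^*(\tube{\xi},\cF)\simeq H^*(\delta^\circ,\cF).
\]

Fix $\tau_0\in\delta^\circ$ and contract $\mathrm{St}$ by $H'(\tau,\lambda)=(1-\lambda)\tau+\lambda\tau_0$. For $\lambda<1$, the point $H'(\tau,\lambda)$ stays in the open face of $\tau$. By Lemma \ref{lem-skel}, the sheaf $H'^{-1}\cF$ is constant on each $\{\tau\}\times[0,1)$. By proper base change on the compact subintervals, it is canonically isomorphic to $p^{-1}\cF$ over $\mathrm{St}\times[0,1)$. Lemma \ref{lem-homot} then identifies the cohomology of both $\mathrm{St}$ and $\delta^\circ$ with the stalk $\cF_{\tau_0}=\sP_{k(S)}$. Hence
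\[
R\Gamma(\tube{S\cap\cU},\cF)\xrightarrow{\ \sim\ }R\Gamma(\tube{\xi},\cF)\simeq\sP_{k(S)}.
\]

Now cover $S$ by finitely many small charts that meet it. The tubes $\tube{S\cap\cU}$ form a finite closed cover of $\tube{S}$. All their intersections are tubes of the same form, and they contain $\tube{\xi}$. By the Mayer--Vietoris sequence and induction on the number of charts, the restriction from $\tube{S}$ to $\tube{\xi}$ is an isomorphism.
\end{proof}

\subsection{The volume as an Euler characteristic}\label{sec-proofs}

\begin{Theorem}\label{thm-euler}
If $\cX$ is a toroidal model of $X$, then $\Psi(X)$ is finite and $\chi(\Psi(X))=\Vol(\cX)$.
\end{Theorem}

\begin{proof}
By Proposition \ref{prop-psi}, $\Psi(X)\simeq\Psi(U)$. The open sets $\tube{E_i}$ cover $U^\an$, and their intersections are disjoint unions of tubes of strata. By Theorem \ref{thm-tube}, $\Psi(U)$ is isomorphic to the alternating \v Cech complex of this cover, with terms
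\[
C^q=\bigoplus_{|I|=q+1}\ \bigoplus_{S\in\pi_0(E_I)}\sP_{k(S)} .
\]
So $\Psi(X)$ is finite.

Let $S$ be a stratum and $\delta$ its face in a small chart. The components of $\cX_k$ containing $S$ correspond to the vertices of $\delta$. Hence $S$ contributes $n_\delta[S]$ to $\chi(C)$, where $n_\delta=\sum(-1)^{|I|-1}$, the sum running over the nonempty sets $I$ of vertices of $\delta$ that lie in no proper face. Clearly $\sum_{\delta'\subseteq\delta}n_{\delta'}=1$. The bounded faces of $\delta$ form a contractible complex, so the sum of $(-1)^{\dim\delta'}$ over them is also $1$. By induction on the dimension, $n_\delta=(-1)^{\dim\delta}$ if $\delta$ is bounded, and $n_\delta=0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-psi}, $\Psi(X)\simeq\Psi(X')$. Apply Proposition \ref{prop-trace} and Theorem \ref{thm-euler}. For the last assertion, take $\cX'=\Spec\cO$.
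\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-complex}]
Each stratum $S$ is now smooth. The homogeneous coordinates of $\cX\subseteq\Pp^N_\cO$ give presentations for $S$ on $\tube{S}$, so reduction defines a global section of $\cF_S$ there. By Yoneda's lemma we get a map $\sP_S\to H^0(\tube{S},\cF)$, compatible with inclusions of strata. Its composite with the restriction to $\tau_0$ is the natural isomorphism $\sP_{k(S)}\to\cF_{\tau_0}$, so the map is an isomorphism.

The \v Cech complex above is therefore the image of $C(\cX)$ under the fully faithful functor $E\mapsto\sP_E$. The first assertion follows, since isomorphic bounded complexes of projectives in $D(\cA)$ are homotopy equivalent. If $X\to\Spec K$ is invertible in $\cB(K)$, the augmentation $C(\cX)\to\Spec k$ is a homotopy equivalence. It remains one after applying the additive functor $V\mapsto\Zz[h_V(L)]$.
\end{proof}

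\section{Applications}\label{sec-app}

We first explain how to apply Theorem \ref{thm-main} to geometric generic fibers, and compare it with $\Vol_{\mathrm{sb}}$. We then treat tropical degenerations and hypersurfaces. Here ``isomorphic'' always refers to the birational category.

\subsection{Change of field}

For geometrically connected varieties, restricting natural transformations defines extension of scalars. By Proposition \ref{prop-yoneda}(1), an isomorphism over an extension is already defined over a finitely generated subextension.

\begin{Remark}\label{rem-geom}
(1) Assume that $\cO$ is complete and $k$ is algebraically closed. Base change to a finite extension of $K$ of ramification index $e$ replaces $\cY_\Delta$ by $\cY_{e\Delta}$. A toroidal model thus remains toroidal, with the same strata. So Theorem \ref{thm-main} holds for geometrically connected $X$ and $X'$ as soon as they become isomorphic over $\overline K$.

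(2) Two varieties over an algebraically closed field that become isomorphic over some extension are already isomorphic. Indeed, we may take the extension to be the function field of a smooth variety. Apply Theorem \ref{thm-main} to constant models along a flag of smooth subvarieties through a closed point.
\end{Remark}

\begin{Corollary}\label{cor-char0}
Let $k$ be algebraically closed of characteristic zero, and $K_\infty=\bigcup_mk((t^{1/m}))$. The stable birational volume $\Zz[\SB(K_\infty)]\to\Zz[\SB(k)]$ descends to a ring morphism
\[
\Zz[\RT(K_\infty)]\to\Zz[\RT(k)].
\]
\end{Corollary}

\begin{proof}
By \cite{NS}, $\Vol_{\mathrm{sb}}$ is a ring morphism, given by \eqref{eq-sb} on strictly semi-stable models over the rings $k[[t^{1/m}]]$. Every smooth projective $K_\infty$-variety has such a model that is projective \cite{KKMS}. Apply Remark \ref{rem-geom}(1).
\end{proof}

\subsection{Tropical degenerations}

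Let $\Pi\subset M_\Rr$ be a lattice polytope of full dimension. Let $w:\Pi\to\Rr$ be a convex function whose domains of linearity form a subdivision into lattice polytopes, and which is integral affine on each of them. Given $c_m\in\cO^\times$, set
\[
f=\sum_{m\in\Pi\cap M}c_m\varpi^{w(m)}z^m,\qquad Z_Q=\Big\{\sum_{m\in Q\cap M}\bar c_mz^m=0\Big\}\subset\Spec k[M]
\]
for each cell $Q$ of the subdivision. The following formula is due to Nicaise and Ottem \cite{NO} for stable birational types in characteristic zero.

\begin{Theorem}\label{thm-trop}
Let $\cO$ be any discrete valuation ring. Assume that all the $Z_Q$ are smooth, and that $U=\{f=0\}\subset\Tt$ is integral and birational to a smooth projective variety $X$. Then $X$ has a toroidal model $\cX$ with
\[
\Vol(\cX)=\sum_{Q\not\subseteq\partial\Pi}(-1)^{\codim Q}[Z_Q],
\]
where $[Z_Q]$ is the sum of the $R$-types of the components of $Z_Q$. If this differs from $[\Spec k]$, then $X$ is not $\Aa^1$-connected, and hence not retract rational.
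\end{Theorem}

\begin{proof}
Let $Q^*$ be the set of $\tau\in N_\Rr$ such that $w+\langle\cdot,\tau\rangle$ attains its minimum at every point of $Q$. It is a polyhedron of dimension $\codim Q$ with vertices in $N$, and it is bounded exactly when $Q\not\subseteq\partial\Pi$. The schemes $\cY_{Q^*}$ glue to a projective toric $\cO$-scheme. Define $\cX$ on $\cY_{Q^*}$ by the equation $f/(\varpi^{w(m_0)}z^{m_0})=0$, where $m_0$ is a vertex of $Q$.

Write $\cY_{Q^*}\simeq\cY'\times\Gm^{\dim Q}$, where $\cY'$ is a toric scheme of the same kind whose closed orbit is a point. The fiber of $\cX$ over this point is a hypersurface in $\Gm^{\dim Q}$ whose product with a torus is $Z_Q$, so it is smooth. By the Jacobian criterion, $\cX\to\cY'$ is smooth along this fiber. Locally there, $\cX$ is \'etale over $\cY'\times\Gm^{\dim Q-1}$.

Every point of $\cX_k$ lies in such a fiber, so $(\cX,U)$ is a toroidal model. Its inner strata are the closures of the components of these fibers, for $Q\not\subseteq\partial\Pi$. The last assertion follows from Theorem \ref{thm-main}.
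\end{proof}

\subsection{Hypersurfaces}

Let $k$ be algebraically closed, of any characteristic. For $d,n\geq1$, let $X_{d,n}\subset\Pp^{n+1}$ be the hypersurface of degree $d$ with indeterminate coefficients $c_m$, over an algebraic closure $\Omega$ of $k(c_m)$.

\begin{Theorem}\label{thm-hyp}
\leavevmode
\begin{enumerate}
\item If $X_{d,n}$ is not $\Aa^1$-connected, it does not have the $R$-type of any variety defined over $k$.
\item Let $n\ge2$. If $X_{d,n}$ or $X_{d,n-1}$ is not $\Aa^1$-connected, then neither is $X_{d+1,n}$.
\end{enumerate}
\end{Theorem}

For stable birational types in characteristic zero, (1) is due to Shinder \cite{Shi} and (2) to Nicaise and Ottem \cite{NO}, and we follow their strategy. Schreieder \cite{Sch} proves variation of stable birational types in any characteristic, under the stronger hypothesis that there is no decomposition of the diagonal.

\begin{proof}
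(1) Suppose $X_{d,n}\simeq V_\Omega$ with $V$ defined over $k$. Let $\Pi$ be the simplex of exponents of degree $d$, and let $w$ induce a unimodular triangulation, which exists by \cite{KKMS}. Every nonempty $Z_Q$ is then smooth and rational. By Theorem \ref{thm-trop} over $\cO=\Omega[[\varpi]]$, the volume is an integer multiple of $[\Spec\Omega]$.

The coefficients $c_m\varpi^{w(m)}$ are algebraically independent over $k$. So the geometric generic fiber is a base change of $X_{d,n}$, and is isomorphic to $V_{\overline K}$. By Remark \ref{rem-geom}(1), the volume is also $[V_\Omega]$. As $\Zz[\RT(\Omega)]$ is free, $V_\Omega$ has the $R$-type of a point, and so does $X_{d,n}$.

(2) Suppose that $X_{d+1,n}$ is $\Aa^1$-connected. Cut the simplex of exponents of degree $d+1$ in $x_0,\dots,x_{n+1}$ by $w=\max(0,m_0-1)$, and take indeterminate coefficients. The lattice points of each cell generate its affine lattice, so all the $Z_Q$ are smooth by Bertini's theorem.

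Three cells are not contained in the boundary. The cell $m_0\ge1$ gives a hypersurface $Y$ of degree $d$ and dimension $n$ with indeterminate coefficients. The cell $m_0=1$ gives $Y\cap\{x_0=0\}$, up to a torus factor. The cell $m_0\le1$ gives a rational variety. By Theorem \ref{thm-trop} and Remark \ref{rem-geom}(1),
\[
Y\simeq Y\cap\{x_0=0\}.
\]
By Remark \ref{rem-geom}(2) and symmetry, the following holds over any algebraically closed field containing $k$: a hypersurface of degree $d$ and dimension $n$ whose coefficients are algebraically independent over $k$ is isomorphic to each of its coordinate hyperplane sections.

For $i=0,\dots,n+1$ in turn, replace the coefficients of the monomials divisible by $x_i$ by new indeterminates. Each step keeps the section $x_i=0$, hence the $R$-type. We end with a hypersurface $Y'\simeq Y$ whose coefficients are independent of those of $Y$. Apply (1) over the algebraic closure of the field generated over $k$ by the coefficients of $Y'$, using Remark \ref{rem-geom}(2) again. It shows that $X_{d,n}$ is $\Aa^1$-connected, and hence so is its section $X_{d,n-1}$.
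\end{proof}

\end{document}
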